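\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\sfT}{\mathsf T}
\newcommand{\sfE}{\mathsf E}
\newcommand{\bfG}{\mathbf G}
\newcommand{\bfM}{\mathbf M}
\newcommand{\calC}{\mathcal C}
\newcommand{\calG}{\mathcal G}
\DeclareMathOperator{\sh}{sh}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\re}{Re}

\title{Power laws and logarithmic corrections for planar FK-percolation}
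\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine, up to multiplicative constants, the one-arm probability of critical FK-percolation on $\bbZ^2$ for every cluster-weight $q\in[1,4]$. It is a pure power for $q<4$ and is of order $R^{-1/8}(\log R)^{-1/16}$ for $q=4$. We estimate the mixing rate with the same precision, and show that the four-arm probability at $q=4$ is of order $R^{-2}\log R$.

This proves the logarithmic corrections predicted for the two-point function, magnetisation and susceptibility of the four-state Potts model, and rules out such corrections for $1<q<4$. The proof rests on an exact determinant formula for loops on a cylinder and uses no scaling limit.
\end{abstract}

\maketitle

\section{Introduction}

Much of the behaviour of planar FK-percolation at and near its critical point is governed by two quantities, the one-arm probability and the mixing rate. The scaling relations of Duminil-Copin and Manolescu \cite{DM22} express the thermodynamic observables through them. Arm separation, obtained in great generality by Gassmann, Manolescu and Mohanarangan \cite{GMM26}, allows arm events to be extended and glued. Both tools lose only constant factors.

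The two quantities themselves are harder to estimate with this precision. Combining a scaling limit with quasi-multiplicativity produces an error at every scale, and hence an estimate of the form $R^{-\alpha+o(1)}$. At $q=4$ this error hides a characteristic feature of the model. Since the work of Nauenberg, Scalapino and Cardy \cite{NS80,CNS80}, the power laws of the four-state Potts model are expected to carry logarithmic factors with universal exponents.

In this paper we prove these predictions for the magnetic observables, and we show that $q=4$ is the only cluster-weight in $(1,4]$ at which they carry such factors. We compute a version of the one-arm probability exactly on a cylinder, then transfer the result to the plane by percolation arguments.

\subsection{Definitions and main results}

Fix $q\in[1,4]$ and write $\sqrt q=2\cos\gamma$ with $\gamma\in[0,\pi/3]$. The critical FK-measure $\phi_G^\xi$ on a finite graph $G$ with boundary condition $\xi$ gives a configuration $\om$ a probability proportional to $\sqrt q^{\,|\om|}q^{k(\om^\xi)}$. Here $|\om|$ counts open edges and $k(\om^\xi)$ counts clusters after the wirings in $\xi$. This corresponds to the edge-parameter $p_c=\sqrt q/(1+\sqrt q)$. Free and wired boundary conditions are denoted by $0$ and $1$, and $\phi$ is the unique measure on $\bbZ^2$.

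Let $\La_R=[-R,R]^2$ and let $e$ be an edge at the origin. The \emph{one-arm probability} and the \emph{mixing rate} are
\[
\pi_1(R)=\phi[0\lra\partial\La_R],\qquad \Delta(R)=\phi^1_{\La_R}[\om_e]-\phi^0_{\La_R}[\om_e].
\]
Let $\pi_4(R)$ be the $\phi$-probability that four arms of alternating colours join $\La_{r_0}$ to $\partial\La_R$, where $r_0$ is a large fixed integer. The symbols $\asymp$, $\lesssim$ and $\gtrsim$ denote comparisons up to positive constants depending only on $q$. The estimates below hold for all large $R$.

\begin{thm}[One arm]\label{thm:one}
Let $\alpha_1=\frac{\pi^2-4\gamma^2}{8\pi(\pi-\gamma)}$. Then
\[
\pi_1(R)\asymp\begin{cases}R^{-\alpha_1}&\text{if }1\le q<4,\\ R^{-1/8}(\log R)^{-1/16}&\text{if }q=4.\end{cases}
\]
\end{thm}

To move away from $p_c$, we also need the mixing rate.

\begin{thm}[Mixing rate]\label{thm:mix}
Let $\iota=\frac{\pi+2\gamma}{2(\pi-\gamma)}$. Then $\Delta(R)\asymp R^{-\iota}$ for $1<q<4$, and $\Delta(R)\asymp R^{-1/2}(\log R)^{-3/4}$ for $q=4$.
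\end{thm}

At $q=4$ the four-arm exponent equals the dimension, so it does not decide whether a large box contains many four-arm points on average. The answer is that it does.

\begin{thm}[Four arms]\label{thm:four}
For $q=4$, $\pi_4(R)\asymp R^{-2}\log R$.
\end{thm}

\subsection{Comments and applications}

\subsubsection*{Thermodynamic quantities}
Let $\mathsf C$ be the cluster of the origin. For the model with edge-parameter $p$, write $\theta(p)$ for the probability that $\mathsf C$ is infinite, $\chi(p)$ for the mean of $|\mathsf C|\mathbf 1_{|\mathsf C|<\infty}$, and $\xi(p)$ for the correlation length. Let $\mathsf m(h)$ be the probability that the origin is connected to the ghost vertex, at $p_c$ and in an external field $h$.

\begin{cor}\label{cor:thermo}
Let $|x|$ and $n$ be large, and let $h>0$ and $t=|p-p_c|>0$ be small, with $p>p_c$ in the case of $\theta$. For $q=4$,
\begin{gather*}
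\phi[0\lra x]\asymp|x|^{-1/4}(\log|x|)^{-1/8},\qquad \phi[|\mathsf C|\ge n]\asymp(n\log n)^{-1/15},\\
\mathsf m(h)\asymp h^{1/15}|\log h|^{-1/15},\qquad
\theta(p)\asymp t^{1/12}|\log t|^{-1/8},\qquad \chi(p)\asymp t^{-7/6}|\log t|^{3/4}.
\end{gather*}
For $1<q<4$, set $\nu=1/(2-\iota)$ and $\zeta=\alpha_1/(2-\alpha_1)$. Then $\xi(p)\asymp t^{-\nu}$, and the five quantities above are of order $|x|^{-2\alpha_1}$, $n^{-\zeta}$, $h^{\zeta}$, $t^{\alpha_1\nu}$ and $t^{-(2-2\alpha_1)\nu}$, respectively.
\end{cor}

By the Edwards--Sokal coupling, the first part describes the critical two-point function, the critical isotherm, the spontaneous magnetisation and the high-temperature susceptibility of the four-state Potts model. The exponents agree with the predictions of \cite{NS80,CNS80,SS97}. Predictions for geometric quantities are discussed in \cite{AA03}.

\subsubsection*{Earlier work}
For $q=2$, estimates of this precision follow from the solution of the Ising model. For $q=4$, the bounds $\pi_1(R)=R^{-1/8+o(1)}$ and $\Delta(R)=R^{-1/2+o(1)}$ were deduced in \cite{CDH+26} from the convergence of the six-vertex height function \cite{DKLM26}. That paper also announces the exponent $\alpha_1$ for all $q\in[1,4]$. Convergence of the loops to a conformal loop ensemble is the subject of \cite{ADH+26} for $q=4$ and of the preprint \cite{OAI26} for $q\in[1,4]$. The continuum values of $\alpha_1$ and $\iota$ were computed in \cite{SSW09,LWZ25}. These results identify exponents only, and we use none of them.

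\subsubsection*{Methods}
We rely on the Baxter--Kelland--Wu correspondence \cite{BKW76} and on the formulas of Gaudin, Korepin and Slavnov for Bethe vectors. Continuation of Bethe roots in the anisotropy goes back to Yang and Yang \cite{YY66}; see \cite{Koz18,DKK+22} for rigorous results on their distribution. Our equation \eqref{eq:z} is a real form of that of Destri and de Vega \cite{DdV95}. Factoring a Cauchy matrix out of Slavnov's determinant is a device we take from Kitanine, Kozlowski, Maillet, Slavnov and Terras \cite{KKM+09}. They work in a non-zero magnetic field, where the roots stay bounded. Here the roots spread over an interval of logarithmic length, which is the source of the logarithms at $q=4$.

\subsection{An exact formula on the cylinder}

Consider the loop representation on an infinite cylinder of even circumference $L$. Let $\bbP_\beta$ be the measure in which contractible loops have weight $\sqrt q$ and loops winding around the cylinder have weight $2\cos\pi\beta$. Let $\mathcal N$ be the number of contractible loops surrounding a fixed vertex $o$. Precise definitions are in Section~\ref{sec:loops}. Set $\sh(x)=\sinh(\gamma x)/\gamma$ and
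\[
k_\vartheta(x)=\frac1{2\pi i}\Big(\frac{e^{-i\vartheta}}{\sh(x-i)}-\frac{e^{i\vartheta}}{\sh(x+i)}\Big).
\]
Here and below, formulas at $\gamma=0$ are understood as limits, so that $\sh(x)=x$ in that case.

\begin{thm}\label{thm:exact}
Let $L$ be large, $0\le\beta<1/2$ and $\vartheta=\gamma+2\pi\beta$. With the real numbers $v_1<\dots<v_{L/2}$ and the weights $w_k>0$ of Lemma~\ref{lem:roots},
\[
\Big|\bbE_\beta\Big[\Big(\frac{\cos\vartheta}{\cos\gamma}\Big)^{\mathcal N}\Big]\Big|
=\frac{\big|\det\big(\delta_{kl}+k_\vartheta(v_k-v_l)w_l\big)\big|}{\det\big(\delta_{kl}+k_\gamma(v_k-v_l)w_l\big)}.
\]
\end{thm}

For $\vartheta=\pi/2$ the left side is $\bbP_\beta[\mathcal N=0]$, which is comparable to $\pi_1(L)$. The matrices on the right discretise convolution operators on an interval of length $T\approx\frac2\pi\log L$. For $q<4$ the kernels decay exponentially, and the determinants are exponential in $T$. For $q=4$ the kernel $k_{\pi/2}$ decays like $1/x$, which produces an extra factor $T^{-1/16}$.

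\medskip\noindent\textbf{Structure of the paper.}
Section~\ref{sec:loops} sets up the transfer matrices and Section~\ref{sec:bethe} describes their leading eigenvectors. Section~\ref{sec:exact} proves Theorem~\ref{thm:exact} and a companion formula for the mixing rate. The determinants are estimated in Section~\ref{sec:det}, and we return to the plane in Section~\ref{sec:FK}.

\section{Loops on a cylinder}\label{sec:loops}

\subsection{Link patterns}

Let $L=2N$ and consider the square grid on a cylinder with columns $1,\dots,L$. A \emph{row} is a horizontal circle of $L$ vertices. A \emph{layer} is the set of vertical edges between two consecutive rows, and layers are indexed by their height. The \emph{seam} is the vertical line between columns $L$ and $1$. Let $o$ be the face at height $0$ on the seam, and colour the faces as a chessboard with $o$ black.

The black faces form a rotated copy of $\bbZ^2$ wrapped on the cylinder, with one edge for each vertex of the grid. A percolation configuration amounts to splitting each vertex of the grid into two turns that avoid the open primal or dual edge. This produces the loops.

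A \emph{pattern} is a system of $N$ disjoint arcs in the half-cylinder below a layer, pairing the edges of that layer, up to isotopy. Its \emph{type} is $\bullet$ if it crosses the seam an even number of times, and $\circ$ otherwise. The nearest-neighbour patterns $\fp^\bullet=(1\,2)(3\,4)\cdots$ and $\fp^\circ=(2\,3)\cdots(L\,1)$, placed at an even height, represent wired and free boundary conditions.

We only consider patterns that can be obtained from $\fp^\bullet$ by adding rows. For $|\beta|\le1/2$, let $\sfT_\beta$ be the non-negative matrix that adds one row. It gives weight $\sqrt q$ to each contractible loop that is closed, and weight $2\cos\pi\beta$ to each winding one.

\begin{lem}\label{lem:PF}
For $|\beta|<1/2$ the matrix $\sfT_\beta$ is primitive. Its Perron--Frobenius vector $f_\beta$, normalised to have mass one, is even and analytic in $\beta$ and is invariant under rotation of the cylinder. The matrix $\sfT_{1/2}^2$ preserves types and is primitive on each of them. As $\beta\to1/2$, $f_\beta$ tends to $f_{\pm1/2}:=f^\bullet+f^\circ$, where $f^\bullet$ and $f^\circ$ are Perron--Frobenius vectors of the two blocks, exchanged by the rotation.
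\end{lem}

\begin{proof}
Choosing all edges of a row to be open, or all to be closed, turns any pattern into either of $\fp^\bullet$ and $\fp^\circ$. A row whose vertices are all split in the same direction acts as a rotation. This gives the first two assertions.

The colour of the region containing the end of the cylinder changes only when a winding loop is closed. At even heights it is black exactly for patterns of type $\bullet$. Two open rows lead from such a pattern to $\fp^\bullet$ without closing a winding loop. Conversely, every such pattern can be produced from wired boundary conditions without winding loops: take any configuration that produces it, and open all edges below the highest winding loop. The same applies to the other type. Finally, a limit point of $f_\beta$ is a rotation-invariant non-negative eigenvector of $\sfT_{1/2}^2$, and this determines it.
\end{proof}

We write $\bbP_{\beta,M}$ for the loop measure with these weights between heights $\pm M$, with $M$ even and both ends free. Expectations under $\bbP_\beta$ are limits as $M\to\infty$.

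\subsection{Arrows}

Let $\mathcal H$ be the complex space spanned by the configurations of $N$ up and $N$ down arrows on a layer, and let $\sigma_j=\pm1$ be the $j$-th arrow. Write $(\cdot,\cdot)$ for the standard \emph{bilinear} form on $\mathcal H$, and $\langle\cdot,\cdot\rangle$ for the Hermitian one. Let $V_\beta$ be the transfer matrix of the six-vertex model with weights $\mathbf a=\mathbf b=1$ and $\mathbf c=2\cos(\gamma/2)$, with an extra factor $e^{i\pi\beta}$ or $e^{-i\pi\beta}$ when the arrow on the seam points right or left. Its transpose is $V_{-\beta}$.

For a pattern $\fp$, define $\Xi_\beta\fp\in\mathcal H$ by summing over the orientations of its arcs. An arc receives a factor $e^{\pm i\gamma/2}$ according to whether it turns left or right, and a factor $e^{\pm i\pi\beta}$ for each crossing of the seam. The correspondence of \cite{BKW76}, in which a quarter-turn has weight $e^{\pm i\gamma/4}$, reads $V_\beta\Xi_\beta=\Xi_\beta\sfT_\beta$.

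Glue the mirror image of a pattern $\fp'$ on top of $\fp$. Reflecting an oriented arc and then reversing it preserves its vertical arrows and its turning, but reverses its crossings of the seam. Summing over orientations, $(\Xi_{-\beta}\fp',\Xi_\beta\fp)$ is therefore the product of the weights of the resulting loops. The same is true of $(\Xi_\beta\fp',\Xi_\beta\fp)$, except that contractible loops surrounding $o$ now have weight $2\cos(\gamma+2\pi\beta)$. Thus $\Phi_\beta=\Xi_\beta f_\beta$ satisfies $(\Phi_{-\beta},\Phi_\beta)>0$, it is an eigenvector of $V_\beta$, and for $|\beta|<1/2$,
\begin{equation}\label{eq:nest}
\bbE_\beta\Big[\Big(\frac{\cos(\gamma+2\pi\beta)}{\cos\gamma}\Big)^{\mathcal N}\Big]=\frac{(\Phi_\beta,\Phi_\beta)}{(\Phi_{-\beta},\Phi_\beta)}.
\end{equation}
Moving the seam across the first column lowers the signed number of crossings by $\sigma_1$. If $\mathsf S$ is the cyclic relabelling $j+1\mapsto j$, the rotation invariance of $f_\beta$ gives
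\begin{equation}\label{eq:shift}
\Phi_\beta=\mathsf S\,e^{-i\pi\beta\sigma_1}\Phi_\beta .
\end{equation}

\section{Bethe vectors}\label{sec:bethe}

\subsection{The algebraic input}

In this section we allow $\gamma\in[0,\pi/2]$. Let $\mathsf L_j(x)$ act on an auxiliary arrow and on the $j$-th arrow. Its diagonal entries are $\sh(x+i/2)$ if the two agree and $\sh(x-i/2)$ if they differ, and the entry exchanging two different arrows is $\sh(i)$. Write $\mathsf L_L\cdots\mathsf L_1=\left(\begin{smallmatrix}\mathsf A&\mathsf B\\ \ast&\mathsf D\end{smallmatrix}\right)$ in the auxiliary space, and set $t_\beta=e^{i\pi\beta}\mathsf A+e^{-i\pi\beta}\mathsf D$. With $U=\prod_{j\text{ even}}\sigma_j$, one has $t_\beta(0)=|\sh(i/2)|^L\,UV_\beta U$ on $\mathcal H$.

Let $\Theta_a(x)=\frac1\pi\arctan(\tanh(\gamma x)\cot(a\gamma))$ and $K=\Theta_1'$. A computation shows that $K(x)=e^{\gamma x}k_\gamma(x)$. For real $v_1<\dots<v_N$, set $Q(x)=\prod_k\sh(x-v_k)$ and
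\begin{align*}
z(x)&=L\Theta_{1/2}(x)-\sum_k\Theta_1(x-v_k)+\frac N2-\beta,\\
\fa(x)&=e^{2\pi iz(x)}=e^{-2\pi i\beta}\,\frac{\sh(x-i/2)^LQ(x+i)}{\sh(x+i/2)^LQ(x-i)},\\
\tau(x)&=e^{i\pi\beta}\sh(x+i/2)^L\,\frac{Q(x-i)}{Q(x)}\,(1+\fa(x)).
\end{align*}
We consider the \emph{Bethe equations}
\begin{equation}\label{eq:bethe}
z(v_k)=k-\tfrac12,\qquad 1\le k\le N.
\end{equation}
Their Jacobian matrix is $\bfG=\big(z'(v_k)\delta_{kl}+K(v_k-v_l)\big)_{k,l}$. Define
\[
\Psi=U\prod_k\frac{\mathsf B(v_k)}{|\sh(v_k+i/2)|^L}\,|{\uparrow\cdots\uparrow}\rangle .
\]
We add a subscript to these objects to indicate the roots or the value of $\beta$ when needed. The following classical facts hold whenever \eqref{eq:bethe} does; see \cite{KBI93}.

\begin{enumerate}[label=(B\arabic*)]
\item $U\Psi$ is an eigenvector of $t_\beta(x)$ with eigenvalue $\tau(x)$, or is zero. Set $\zeta_k=-\sh(v_k-i/2)/\sh(v_k+i/2)$. Up to a common factor, the coefficient of $\Psi$ with down arrows at $x_1<\dots<x_N$ is
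\[
\sum_{P\in\mathfrak S_N}\sgn(P)\prod_{k<l}\sh(v_{P(l)}-v_{P(k)}+i)\prod_k\zeta_{P(k)}^{x_k}.
\]
\item (Gaudin, Korepin \cite{Kor82}) $\|\Psi\|^2=\det\bfG\cdot\prod_k2\pi|Q(v_k-i)/Q'(v_k)|$.
\item (Slavnov \cite{Sla89}) If $u$ solves \eqref{eq:bethe}, for any value of $\beta$, and $v$ is any set of $N$ real numbers disjoint from $u$, then
\[
|\langle\Psi_u,\Psi_v\rangle|=\prod_k|\sh(v_k+i/2)|^{-L}\cdot\Big|\frac{\det(\partial\tau_u(v_k)/\partial u_j)}{\det(1/\sh(v_k-u_j))}\Big|.
\]
\end{enumerate}

\subsection{Locating the roots}

Let $s(x)=\#\{k:v_k\le x\}-z(x)$. Call a solution of \eqref{eq:bethe} \emph{admissible} if $|s|\le1/2$ on $\bbR$. Set
\[
\ell=\tfrac1\pi\log L,\qquad d(x)=1+\big|\ell-|x|\big|,\qquad I=[v_1,v_N].
\]

\begin{lem}\label{lem:roots}
For $L$ large, there is a family of admissible solutions depending continuously on $(\gamma,\beta)\in\big([0,\frac\pi3]\times[-\frac12,\frac12]\big)\cup\big([0,\frac\pi2]\times\{0\}\big)$. It is analytic in $\beta\in(-\frac12,\frac12)$, and the roots at $-\beta$ are the opposites of those at $\beta$. Moreover $v_1=-\ell+O(1)$, $v_N=\ell+O(1)$, and
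\begin{equation}\label{eq:density}
z'\asymp e^{\pi d}\quad\text{and}\quad|z''|\lesssim z'\qquad\text{on }I.
\end{equation}
In particular $w_k:=1/z'(v_k)$ is positive and $\bfG$ is positive definite.
\end{lem}

\begin{proof}
Our convention is $k(x)=\frac1{2\pi}\int e^{i\om x}\hat k(\om)\,d\om$. Let $b=\pi/(2\gamma)$. The transform of $\Theta_a'$ is $\sinh((b-a)\om)/\sinh(b\om)\ge0$. Define $J$ by $\hat J=\hat K/(1+\hat K)$, and let $\rho(x)=1/(2\cosh\pi x)$. Comparing transforms gives $\Theta_{1/2}'=\rho+K*\rho$ and $J=\rho*P$, where
\[
P(x)=\frac1{2b-1}\cdot\frac{\sin\frac{\pi}{2b-1}}{\cosh\frac{2\pi x}{2b-1}-\cos\frac{\pi}{2b-1}}\ge0
\]
(and $P=0$ if $\gamma=\pi/2$). The mass of $J$ is $m=\frac{\pi-2\gamma}{2(\pi-\gamma)}\le\frac12$, and $\|J'\|_1\le\|\rho'\|_1=1$. For $\gamma\le\pi/3$ we have $P(x)\gtrsim e^{-\pi|x|}$, uniformly in $\gamma$. Hence in this range $J(x)\gtrsim(1+|x|)e^{-\pi|x|}$, and $\pi J+J'=(\pi\rho+\rho')*P$ is bounded below by a positive constant on each compact set.

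Let $Z(x)=L\int_{-\infty}^x\rho$, so that $0<Z<N$ and $Z'=N\sin(\pi Z/N)$. The definition of $z$ can be written as $(z-Z)+K*(z-Z)=-\beta-K*s$. Inverting,
\begin{equation}\label{eq:z}
z=Z-(1-m)\beta-J*s.
\end{equation}

\smallskip\noindent\textbf{A priori bounds.}
Take an admissible solution. By \eqref{eq:z}, $|z-Z|\le\frac12$, $|z'-Z'|\le\frac12$ and $|z''-Z''|\lesssim1$. Since $|s|$ is the distance from $z$ to $\bbZ$, there are $C_0,c>0$ such that
\begin{equation}\label{eq:gain}
|s|\le\tfrac14\text{ on a subset of measure $c$ of each unit interval in }[-\ell+C_0,\ell-C_0].
\end{equation}
We claim that
\begin{equation}\label{eq:claim}
\tfrac12\le z(x)\le N-\tfrac12\quad\Longrightarrow\quad|x|\le\ell+O(1)\ \text{ and }\ z'(x)\gtrsim1.
\end{equation}
If $\beta=0$, then $Z(x)\in[\frac14,N-\frac14]$, so that $Z'(x)\ge\sin\frac\pi4$ and the claim follows. Otherwise $\gamma\le\pi/3$, and by symmetry we may assume $x\ge0$. Put $y=N-Z(x)$, so that $y\asymp e^{-\pi(x-\ell)}$. By \eqref{eq:z},
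\[
y=\big(N-\tfrac12-z(x)\big)+(1-m)(\tfrac12-\beta)+J*(\tfrac12-s)(x)\ \ge\ J*(\tfrac12-s)(x).
\]
For $x\ge\ell$, \eqref{eq:gain} shows that the right side is $\gtrsim(x-\ell)e^{-\pi(x-\ell)}$. This bounds $x-\ell$. If $y\ge1$, then $Z'(x)\ge2$ and $z'(x)\ge1$. If $y\le1$, then $x=\ell+O(1)$ and $Z'(x)=\pi y-O(N^{-2})$, so that
\[
z'(x)=Z'(x)+J'*(\tfrac12-s)(x)\ge(\pi J+J')*(\tfrac12-s)(x)-O(N^{-2})\gtrsim1,
\]
again by \eqref{eq:gain}. This proves \eqref{eq:claim}. Together with the bounds on $z-Z$, it yields all the stated estimates. The matrix $\bfG$ is positive definite because $\hat K\ge0$.

\smallskip\noindent\textbf{Continuation.}
Admissibility is a closed condition and the roots are bounded, so admissible solutions form a compact set. Suppose $|\beta|<1/2$. For an admissible solution, $z$ stays in $(-\frac12,N+\frac12)$, has limits $-\beta$ and $N-\beta$, and crosses each level $k-\frac12$ once and transversally. These properties imply admissibility and are stable under perturbation.

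By the implicit function theorem, admissible solutions therefore form a covering of the simply connected set of parameters with $|\beta|<1/2$. At $(\gamma,\beta)=(\pi/2,0)$ we have $z=Z$, so the covering has exactly one sheet. This gives existence, analyticity and symmetry. At a parameter with $|\beta|=1/2$, the limit points of the family form a connected set of non-degenerate solutions, hence a single point. The family thus extends continuously.
\end{proof}

From now on $v$ denotes the roots at $\beta$ and $u$ those at $-\beta$. We set
\[
\Sigma=\sum_k(v_k-u_k)=2\sum_kv_k,\qquad r=Q_v/Q_u.
\]

\subsection{Identifying the eigenvector}

\begin{lem}\label{lem:ident}
For $\gamma\le\pi/3$ and $|\beta|\le1/2$, the vectors $\Phi_\beta$ and $\Psi_\beta$ are proportional. Moreover $\tau_\beta=\tau_{-\beta}$ and $\Phi_{-\beta}=e^{\gamma\Sigma}\,\overline{\Phi_\beta}$.
\end{lem}

\begin{proof}
By (B2), $\Psi_\beta\ne0$. At $(\gamma,\beta)=(\pi/2,0)$, the sum in (B1) is a Vandermonde determinant in $\zeta_k=e^{2\pi i(k-(N+1)/2)/L}$. It is proportional to $\prod_{k<l}\sin(\pi(x_l-x_k)/L)>0$. So $\Psi_0$ is the Perron--Frobenius vector of the symmetric primitive matrix $V_0$. The top eigenvalue is simple, so by continuity this remains true for all $\gamma$.

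The vector $\mathbf d=\Xi_\beta\fp^\bullet=(e^{i\gamma/2}{\downarrow\uparrow}+e^{-i\gamma/2}{\uparrow\downarrow})^{\otimes N}$ does not depend on $\beta$. Only coefficients with $x_k\in\{2k-1,2k\}$ contribute to $(\mathbf d,\Psi)$. By (B1), the sum over them factorises, as in \cite{Poz14}:
\begin{equation}\label{eq:dimer}
(\mathbf d,\Psi)=\Psi(1,3,\dots)\prod_k\big(e^{i\gamma/2}+e^{-i\gamma/2}\zeta_k\big)=\Psi(1,3,\dots)\prod_k\frac{\sh(i)\,e^{\gamma v_k}}{\sh(v_k+i/2)}.
\end{equation}
The formula for $(\overline{\mathbf d},\Psi)$ is the same, with $e^{-\gamma v_k}$ in place of $e^{\gamma v_k}$.

In particular $(\mathbf d,\Psi_0)\ne0$. Hence the direction of $V_0^M\mathbf d=\Xi_0\sfT_0^M\fp^\bullet$ converges both to that of $\Psi_0$ and to that of $\Phi_0$. For small $\beta$, the top eigenvalue of $V_0$ continues to a simple eigenvalue of $V_\beta$, so $\Phi_\beta$ and $\Psi_\beta$ are proportional. Reversing all arrows conjugates $t_\beta(x)$ to $t_{-\beta}(x)$. By simplicity it maps $U\Psi_\beta$ to a multiple of $U\Psi_{-\beta}$, whence $\tau_\beta=\tau_{-\beta}$. Both statements extend to $|\beta|\le1/2$ by analyticity and continuity.

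By (B1), $\Psi_{-\beta}$ is proportional to $\overline{\Psi_\beta}$. Thus $\Phi_{-\beta}=\varrho\,\overline{\Phi_\beta}$, and $\varrho>0$ since $(\Phi_{-\beta},\Phi_\beta)>0$. The number $(\mathbf d,\Phi_\beta)$ is a sum of loop weights, so it is positive and even in $\beta$. Therefore $\varrho=|(\mathbf d,\Phi_\beta)/(\overline{\mathbf d},\Phi_\beta)|$, which equals $e^{\gamma\Sigma}$ by \eqref{eq:dimer}.
\end{proof}

Suppose that $u$ and $v$ are disjoint. The identities $\fa_v(v_k)=-1$ and $\tau_u(v_k)=\tau_v(v_k)$ then become, with $z=z_v$,
\begin{equation}\label{eq:a}
\fa_u(v_k)=-e^{4\pi i\beta}\frac{r(v_k-i)}{r(v_k+i)},\qquad
1+\fa_u(v_k)=-2\pi i\,e^{2\pi i\beta}z'(v_k)\frac{r(v_k-i)}{r'(v_k)}.
\end{equation}

\subsection{Sums over the roots}

By \eqref{eq:density}, $v_{k+1}-v_k\asymp w_k$ and $v_{k+1}-v_k=w_k+O(w_k^2)$. Between these two roots, $s(x)=\frac12-(x-v_k)/w_k+O(w_k)$. Also $w_1\asymp w_N\asymp1$. Let $C_1$ be a constant larger than all the gaps. For any $C^1$ function $f$ with values in a Banach space, we obtain
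\begin{equation}\label{eq:quad}
\Big\|\sum_kw_kf(v_k)-\int_If\Big\|+\Big\|\int_Ifs\Big\|\lesssim\sum_kw_k^2\sup_{|x-v_k|\le C_1}\big(\|f(x)\|+\|f'(x)\|\big).
\end{equation}
The term $k=N$ on the left may be omitted. Note that $\sum_kw_k^2d(v_k)^p\lesssim1$ for each fixed $p$.

\begin{lem}\label{lem:b}
For $\gamma=0$ and $\beta=1/4$, we have $\Sigma\asymp\ell$. For $\gamma\le\pi/3$ and $\beta=1/2$, we have $u_1<v_1<u_2<\dots<u_N<v_N$ and
\[
b_k:=\frac\pi{r'(v_k)}\asymp w_k\Big|\frac{\sh(\ell+v_k+i)}{\sh(\ell-v_k+i)}\Big|^{1-m}.
\]
\end{lem}

\begin{proof}
We have $J+|J'|\lesssim(1+|x|)^{-p-1}$, with $p=1$ if $\gamma=0$ and $p=2$ if $\gamma>0$. Applying \eqref{eq:quad} on $I$ and $|s|\le\frac12$ outside $I$ gives $|J*s|\lesssim d^{-p}$ on $[-\ell,\ell]$. By \eqref{eq:z},
\[
F:=z_u-z_v=2\beta(1-m)-J*(s_u-s_v).
\]
The difference of the counting functions of $u$ and $v$ is $F+s_u-s_v$. It is bounded, and vanishes for $|x|\ge\ell+O(1)$. If $g'$ and $g''$ are bounded, then \eqref{eq:quad} yields
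\begin{equation}\label{eq:sum}
\sum_k\big(g(v_k)-g(u_k)\big)=2\beta(1-m)\big(g(\ell)-g(-\ell)\big)+O\Big(1+\int_{-\ell}^\ell|g'|\,d^{-p}\Big).
\end{equation}
Taking $g(y)=y$ gives $\Sigma=\ell/2+O(\log\ell)$ in the first case.

Now let $\beta=1/2$. By \eqref{eq:gain}, both $|J*s_u|$ and $|J*s_v|$ are at most $m/2-c$ on $I$, for some $c>0$. Hence $F\in[c,1-c]$ on $I$. Thus $z_u(v_k)\in(k-\frac12,k+\frac12)$, which proves the interlacing and shows that $b_k>0$. It also gives $|1+\fa_u(v_k)|\asymp1$, so $b_k\asymp w_k/|r(v_k-i)|$ by \eqref{eq:a}. To conclude, apply \eqref{eq:sum} to $g(y)=\log|\sh(y-v_k+i)|$. The error is bounded: $d^{-2}$ is integrable, and for $\gamma=0$ both $g'$ and $d^{-1}$ are bounded in $L^2$.
\end{proof}

\section{Two determinant formulas: Proof of Theorem~\ref{thm:exact}}\label{sec:exact}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
The squares of both sides are analytic in $\beta$. We may therefore take $\beta$ close to $1/2$, so that $u$ and $v$ are disjoint by Lemma~\ref{lem:b}. For a function $f$, set
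\[
\mathcal B_kf=(1+\fa_u(v_k))f(v_k)-f(v_k-i)-\fa_u(v_k)f(v_k+i).
\]
This vanishes on constants. The function $c(x)=e^{\gamma x}/\sh(x)$ differs from $\sh'/\sh$ by a constant, so differentiating $\tau_u$ gives
\[
\frac{\partial\tau_u(v_k)}{\partial u_j}=e^{-i\pi\beta}\sh(v_k+i/2)^L\frac{Q_u(v_k-i)}{Q_u(v_k)}\,\mathcal B_k\,c(\cdot-u_j).
\]

The functions $c(\cdot-u_j)$ span the rational functions of $e^{2\gamma x}$ (of $x$, if $\gamma=0$) that vanish at $x=-\infty$ and whose only poles are simple ones at the $u_j$. Another basis of this space is
\[
f_l(x)=\frac{r(x)\,c(x-v_l)}{r'(v_l)},\qquad\text{for which }f_l(v_k)=\delta_{kl}.
\]
The determinant of the change of basis is $\det(c(v_k-u_j))=e^{\gamma\Sigma}\det(1/\sh(v_k-u_j))$. By \eqref{eq:a},
\begin{equation}\label{eq:Bf}
\mathcal B_kf_l=-2\pi i\,e^{2\pi i\beta}\frac{r(v_k-i)}{r'(v_l)}\,\bfM^\beta_{kl},\qquad
\bfM^\beta_{kl}:=z'(v_k)\delta_{kl}+e^{\gamma(v_k-v_l)}k_\vartheta(v_k-v_l).
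\end{equation}
Inserting this in (B3), we find
\[
|\langle\Psi_u,\Psi_v\rangle|=e^{\gamma\Sigma}\,|\det\bfM^\beta|\prod_k2\pi|Q_v(v_k-i)/Q_v'(v_k)|.
\]
By (B2) and the symmetry of the roots, $\|\Psi_u\|=\|\Psi_v\|$. Hence the unit vector $\psi_\beta=\Phi_\beta/\|\Phi_\beta\|$ satisfies
\begin{equation}\label{eq:overlap}
|(\psi_\beta,\psi_\beta)|=e^{\gamma\Sigma}\,|\det\bfM^\beta|/\det\bfG.
\end{equation}
By Lemma~\ref{lem:ident}, the right side of \eqref{eq:nest} is $e^{-\gamma\Sigma}(\psi_\beta,\psi_\beta)$. It remains to conjugate $\bfM^\beta$ and $\bfG$ by $\operatorname{diag}(e^{\gamma v_k})$ and to multiply their columns by $w_l$.
\end{proof}

The second formula concerns $\beta=1/2$, where winding loops are forbidden. Let $\sfE$ act on the first two arrows as $\mathbf y\mathbf y^{\mathsf T}$, where $\mathbf y=e^{i\gamma/2}{\downarrow\uparrow}+e^{-i\gamma/2}{\uparrow\downarrow}$. In terms of loops, it cuts the first two edges of the layer, then joins their two lower halves and their two upper halves. Define
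\[
X^\star=\frac{(\Xi_{-1/2}f^\star,\sfE\,\Xi_{1/2}f^\star)}{(\Xi_{-1/2}f^\star,\Xi_{1/2}f^\star)}\quad\text{for }\star\in\{\bullet,\circ\},\qquad D_L=X^\bullet-X^\circ.
\]
Let $\bfM=\bfM^{1/2}=(z'(v_k)\delta_{kl}-K(v_k-v_l))$, and let $\bfM'$ be $\bfM$ without its last row and column.

\begin{prop}\label{prop:D}
At $\beta=1/2$ we have $\bfM b=0$, the matrix $\bfM'$ is positive definite, and
\[
|D_L|=4\pi|\sh(i)|\,\frac{\det\bfM'}{b_N^2\det\bfG}.
\]
\end{prop}

\begin{proof}
Take $\beta$ close to $1/2$ and define $b_l=\pi/r'(v_l)$ for this $\beta$ too. Since $r(\pm\infty)=e^{\mp\gamma\Sigma}$, we have $\sum_lf_l=1-e^{-\gamma\Sigma}r$. Applying $\mathcal B_k$ and using \eqref{eq:a} and \eqref{eq:Bf} gives the first identity below. The partial fraction expansion of $1/r$ gives the second:
\begin{equation}\label{eq:null}
(\bfM^\beta b)_k=e^{-\gamma\Sigma}\sin2\pi\beta\quad\text{for all }k,\qquad\sum_lb_l=\pi\sh(\Sigma).
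\end{equation}
In particular $\bfM b=0$. For vectors of the form $y_k=b_kg_k$, this implies
\begin{equation}\label{eq:form}
y^{\mathsf T}\bfM y=\tfrac12\sum_{k,l}K(v_k-v_l)\,b_kb_l\,(g_k-g_l)^2.
\end{equation}
So $b$ spans the kernel of $\bfM$, the matrix $\bfM'$ is positive definite, and the adjugate of $\bfM$ is $b_N^{-2}\det\bfM'\cdot bb^{\mathsf T}$.

By \eqref{eq:shift}, $(1-\cos2\pi\beta)(\psi_\beta,\psi_\beta)=-i\sin(2\pi\beta)(\psi_\beta,\sigma_1\psi_\beta)$. Combine this with \eqref{eq:overlap}, apply Cramer's rule to \eqref{eq:null}, and let $\beta\to1/2$. With $\psi=\psi_{1/2}$, we get
\begin{equation}\label{eq:ff}
|(\psi,\sigma_1\psi)|=2\pi\sh(\Sigma)\frac{\det\bfM'}{b_N^2\det\bfG}.
\end{equation}
Equation \eqref{eq:shift} also gives $(\psi,\sigma_2\psi)=-(\psi,\sigma_1\psi)$.

Next, $\Xi_{-1/2}$ equals $\Xi_{1/2}$ on patterns of type $\bullet$ and $-\Xi_{1/2}$ on those of type $\circ$. Gluing patterns of different types creates an odd number of winding loops, with or without $\sfE$, and so contributes zero. The denominators of $X^\bullet$ and $X^\circ$ are equal by rotation. It follows that
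\[
(\Phi_{1/2},\sfE\Phi_{1/2})=(\Phi_{-1/2},\sfE\Phi_{-1/2})=\tfrac12D_L\,(\Phi_{-1/2},\Phi_{1/2}).
\]
By Lemma~\ref{lem:ident}, this says that $(\psi,\sfE\psi)=\frac12e^{\gamma\Sigma}D_L$ and $(\psi,\overline\sfE\psi)=\frac12e^{-\gamma\Sigma}D_L$. Since $\sfE-\overline\sfE=-i\sin\gamma\,(\sigma_1-\sigma_2)$, subtracting gives
\[
|D_L|\sinh(\gamma\Sigma)=2\sin\gamma\,|(\psi,\sigma_1\psi)|.
\]
Together with \eqref{eq:ff}, this proves the formula for $\gamma>0$. Both sides are continuous at $\gamma=0$.
\end{proof}

\section{Estimating the determinants}\label{sec:det}

Set $\mu=\sum_kw_k\delta_{v_k}$, $\mu'=\mu-w_N\delta_{v_N}$ and $T=|I|=2\ell+O(1)$. For a kernel $k$, write $\det_\mu(1+k)$ for the determinant on $L^2(\mu)$ of the operator $1+k(x-y)$. Define $\det_{\mu'}$ in the same way, and $\det_I$ using Lebesgue measure on $I$. Let $\beta_*=\frac14-\frac\gamma{2\pi}$, which corresponds to $\vartheta=\pi/2$. By the previous section,
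\begin{equation}\label{eq:two}
\bbP_{\beta_*}[\mathcal N=0]=\frac{|\det_\mu(1+k_{\pi/2})|}{\det_\mu(1+k_\gamma)},\qquad
|D_L|\asymp\frac{\det_{\mu'}(1-K)}{b_N^2\det_\mu(1+K)},
\end{equation}
with the roots taken at $\beta_*$ and at $1/2$, respectively. We shall use that
\begin{equation}\label{eq:symbol}
\hat k_\vartheta(\om)=\frac{\cosh((\frac\pi{2\gamma}-1)\om+i\vartheta)}{\cosh(\frac\pi{2\gamma}\om)},
\end{equation}
which has non-negative real part for $|\vartheta|\le\pi/2$. At $\gamma=0$ it equals $e^{-|\om|+i\vartheta\sgn\om}$, and $K(x)=1/(\pi(1+x^2))$.

\subsection{From sums to integrals}

\begin{lem}\label{lem:compare}
Each of the four determinants in \eqref{eq:two} is comparable to the corresponding $\det_I$.
\end{lem}

\begin{proof}
Let $\chi_x(\om)=(2\pi)^{-1/2}e^{-|\om|/2-i\om x}\in L^2(\bbR)$. Each kernel $k$ in question can be written as $k(x-y)=\langle\chi_x,Y\chi_y\rangle$, where $Y$ is multiplication by the bounded function $e^{|\om|}\hat k(\om)$. For a measure $\nu$, define $\Gamma_\nu:L^2(\nu)\to L^2(\bbR)$ by $\Gamma_\nu g=\int g(x)\chi_x\,d\nu(x)$, and let $B_\nu=\Gamma_\nu\Gamma_\nu^*$. Then
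\[
{\det}_\nu(1+k)=\det(1+YB_\nu),\qquad(1+YB_\nu)^{-1}=1-Y\Gamma_\nu(1+k)^{-1}\Gamma_\nu^*.
\]
Applying \eqref{eq:quad} to $x\mapsto\chi_x\chi_x^*$ shows that $B_\mu-B_I$ and $B_{\mu'}-B_I$ are bounded in trace norm. Also $\|B_I\|\le1$. Recall that
\begin{equation}\label{eq:lip}
|\det(1+A)|\le|\det(1+A')|\exp\big(\|(1+A')^{-1}\|\,\|A-A'\|_1\big).
\end{equation}
It therefore suffices that $1+k$ has a bounded inverse on both spaces. This holds when $\re\hat k\ge0$, which leaves only $1-K$.

\smallskip\noindent\textbf{The operator $1-K$ for $\gamma>0$.}
On $L^2(I)$ we have $\|K\|\le\hat K(0)<1$. For $\mu'$, group the roots into the blocks $\mathcal J_0=\{N\}$ and $\mathcal J_j=\{k:(j-1)C_1<v_N-v_k\le jC_1\}$. The non-empty ones have $\mu$-mass of order one. By Lemma~\ref{lem:b}, $b_k/w_k\asymp b_Ne^{-aj}$ on $\mathcal J_j$, for some $a>0$.

Let $y_k=b_kg_k$ with $g_N=0$. Let $G_j$ be the quadratic mean of $g$ on $\mathcal J_j$, and $\varepsilon_j$ that of $g_k-g_l$ on $\mathcal J_j\times\mathcal J_{j-1}$, both with respect to $\mu$. Then $G_j\le\varepsilon_1+\dots+\varepsilon_j$. Young's convolution inequality and \eqref{eq:form} give
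\[
\sum_ky_k^2/w_k\asymp b_N^2\sum_je^{-2aj}G_j^2\lesssim b_N^2\sum_je^{-2aj}\varepsilon_j^2\lesssim y^{\mathsf T}\bfM y.
\]
This says that $1-K\gtrsim1$ on $L^2(\mu')$, as required.

\smallskip\noindent\textbf{The operator $1-K$ for $\gamma=0$.}
Here $Y=-1$. Both $1-B_I$ and $1-B_{\mu'}$ are positive and invertible, but their inverses are not bounded uniformly in $L$. For either measure $\nu$, consider
\[
\calG_\nu(x)=\langle\chi_x,(1-B_\nu)^{-1}\chi_x\rangle=\sum_{n\ge0}\int K(x-y_1)K(y_1-y_2)\cdots K(y_n-x)\,d\nu^{\otimes n}(y).
\]
Concavity of $\log\det$ gives $\log\det(1-B_{\nu'})-\log\det(1-B_\nu)\le\int\calG_\nu\,d(\nu-\nu')$. From $|K'|\le K$ and $K(y-x)\le2(1+|x-x'|^2)K(y-x')$, we obtain $|\calG_\nu'|\le2\calG_\nu$ and
\[
\calG_\nu(x)\lesssim d(x)^4\max\{\calG_\nu(v_1),\calG_\nu(v_N)\}.
\]
By \eqref{eq:quad}, it is enough to bound $\calG_\nu$ at $v_1$ and $v_N$ for both measures.

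We have $K^{*n}(0)=1/(\pi n)$. By cyclic symmetry, a bridge of $n$ steps stays positive with probability $1/n$. So $\calG_I\le\sum_n1/(\pi n^2)$ at both endpoints.

For $\mu'$, we have $\calG_{\mu'}(x)=K(0)+\kappa^{\mathsf T}(\bfM')^{-1}\kappa$, where $\kappa=(K(x-v_k))_{k<N}$. As $\det\bfM=0$, the Schur complement formula gives $\calG_{\mu'}(v_N)=z'(v_N)\lesssim1$. At $x=v_1$, the vector $\kappa$ is the first column of $z'(v_1)-\bfM'$, so that
\[
\calG_{\mu'}(v_1)=z'(v_1)^2(\bfM')^{-1}_{11}-z'(v_1).
\]
It remains to prove that $y_1^2\lesssim y^{\mathsf T}\bfM y$ whenever $y_N=0$.

We now use the blocks $\mathcal J_0=\{1\}$, $\mathcal J_j=\{k:2^jC_1\le v_k-v_1<2^{j+1}C_1\}$ for $1\le j\le n$, and $\mathcal J_{n+1}=\{N\}$, where $n$ is maximal with $2^{n+1}C_1\le T$. By Lemma~\ref{lem:b}, $\sum_{k\in\mathcal J_j}b_k\gtrsim2^{3j/2}b_1$ for $j\le n$, and $b_N\asymp2^nb_1$. Between $\mathcal J_j$ and $\mathcal J_{j+1}$ we have $K\gtrsim4^{-j}$. Write $y_k=b_kg_k$ and let $\bar g_j$ be the $b$-weighted mean of $g$ on $\mathcal J_j$. By \eqref{eq:form} and Jensen's inequality,
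\[
2^{j/2}b_1^2(\bar g_j-\bar g_{j+1})^2\lesssim y^{\mathsf T}\bfM y\qquad\text{for }0\le j\le n.
\]
Taking square roots and summing over $j$ concludes the proof.
\end{proof}

\subsection{Convolution operators on an interval}

We recall the Akhiezer--Kac theorem \cite[Chapter~10]{BS06}. Suppose that $k$ and $\hat k$ are integrable, that $\int|x||k(x)|^2dx<\infty$ and that $\re(1+\hat k)>0$. Define $\kappa$ by $\hat\kappa=\log(1+\hat k)$. Then, as $t\to\infty$,
\begin{equation}\label{eq:AK}
\log{\det}_{[0,t]}(1+k)=t\kappa(0)+\int_0^\infty x\,\kappa(x)\kappa(-x)\,dx+o(1).
\end{equation}
This covers all our kernels except $k_{\pi/2}$ and $-K$ at $\gamma=0$, whose symbols have a jump and a zero. Such singularities are the subject of Fisher--Hartwig theory; see \cite{BW83} for jumps. The two cases we need have short proofs, the second using the method of Kac \cite{Kac54}.

\begin{lem}\label{lem:FH}
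For $\gamma=0$, with $\kappa$ defined as above in each case,
\[
{\det}_I(1+k_{\pi/2})\asymp e^{T\kappa(0)}T^{-1/16},\qquad{\det}_I(1-K)\asymp e^{T\kappa(0)}T^{1/4}.
\]
\end{lem}

\begin{proof}
\textbf{The jump.}
In $\hat k_{\pi/2}=i\sgn(\om)e^{-|\om|}$, replace $\sgn\om$ by $T\om$ for $|\om|\le1/T$. Call the new kernel $\tilde k$, and let $\tilde\kappa$ be associated with it. On $I$ the change has bounded trace norm. By \eqref{eq:lip}, it alters the determinant by a bounded factor. By Plancherel's identity, $\int x^2(|\tilde k|^2+|\tilde\kappa|^2)\lesssim T$.

We first show that \eqref{eq:AK} holds for $\tilde k$ already at $t=T$, with error $O(1)$. Let $A,B,C$ be consecutive intervals with $|B|=T$. Let $W=1+\tilde k$ on their union and $H=W^{-1}$, and use subscripts for blocks. By Jacobi's identity,
\begin{equation}\label{eq:jacobi}
\frac{\det W\det W_B}{\det W_{A\cup B}\det W_{B\cup C}}=\frac{\det H_{A\cup C}}{\det H_A\det H_C}=\det\big(1-H_A^{-1}H_{AC}H_C^{-1}H_{CA}\big).
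\end{equation}
Since $\re W=1$ and $\|W\|\le\sqrt2$, we have $\|H\|\le1$ and $\re H\ge\frac12$. So $H_A$, $H_C$ and $H_{A\cup C}$ have bounded inverses, and hence so does the operator in the last determinant.

Let $\eta$ be the continuous function equal to $0$ on $A$, to $1$ on $C$, and affine on $B$. The blocks $H_{AC}$ and $H_{CA}$ are, up to sign, blocks of $[H,\eta]=-H[W,\eta]H$. In Hilbert--Schmidt norm, $\|[W,\eta]\|_2^2\le T^{-1}\int x^2|\tilde k|^2\lesssim1$. By \eqref{eq:lip}, the ratio \eqref{eq:jacobi} is therefore of order one. Letting $|A|,|C|\to\infty$ and using \eqref{eq:AK} gives
\[
\log\det W_B=T\tilde\kappa(0)+\int_0^\infty x\,\tilde\kappa(x)\tilde\kappa(-x)\,dx+O(1).
\]

Now $\tilde\kappa=\kappa+O(1/T)$ uniformly, and the integral over $x>T$ is at most $T^{-1}\int x^2|\tilde\kappa|^2\lesssim1$. The function $\hat\kappa$ jumps by $i\pi/2$ at $0$, so integration by parts gives $\kappa(x)=-\frac1{4x}+O(x^{-2})$ for $|x|\ge1$. The integral is thus $-\frac1{16}\log T+O(1)$.

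\smallskip\noindent\textbf{The zero.}
Let $(S_k)_{k\le n}$ be a bridge with step density $K$, and let $\mathcal R_n=\max S_k-\min S_k$. The trace of $K^n$ on $I$ is $\bbE[(T-\mathcal R_n)_+]/(\pi n)$. Since $\kappa(0)=-\sum_n1/(\pi n^2)$,
\[
\log{\det}_I(1-K)=T\kappa(0)+\sum_{n\ge1}\frac{\bbE[\min(T,\mathcal R_n)]}{\pi n^2}.
\]
The terms with $n>T$ sum to $O(1)$.

The unconditioned walk leaves $[-x,x]$ within $n$ steps with probability $O(n/x)$. After that, its density at $0$ at time $n$ is at most $n/(\pi x^2)$. Hence $\bbP[\mathcal R_n>x]\lesssim(n/x)^3$ and $\bbE[(\mathcal R_n-T)_+]\lesssim n^3/T^2$. For $n\le T$, we may therefore replace $\min(T,\mathcal R_n)$ by $\mathcal R_n$ at a total cost $O(1)$. Kac's identity for sums of exchangeable variables and the explicit density of $S_k$ give
\[
\bbE[\mathcal R_n]=\sum_{k=1}^{n-1}\frac{\bbE|S_k|}k=\frac n\pi\sum_{k=1}^{n-1}\frac{\log((n-k)/k)}{n-2k}=\frac{\pi n}4+O(\log n),
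\]
with the term $k=n/2$ read as a limit. Summing over $n\le T$ yields $\frac14\log T+O(1)$.
\end{proof}

\subsection{Conclusion}

\begin{prop}\label{prop:cyl}
For $q<4$, $\bbP_{\beta_*}[\mathcal N=0]\asymp L^{-\alpha_1}$ and $|D_L|\asymp L^{-\iota}$. For $q=4$, the same holds with additional factors $(\log L)^{-1/16}$ and $(\log L)^{-3/4}$, respectively.
\end{prop}

\begin{proof}
By \eqref{eq:two}, \eqref{eq:AK} and Lemmas~\ref{lem:compare} and~\ref{lem:FH}, it remains to compute $\kappa(0)$ and $b_N$. Let $a=\pi/\gamma-1$. For $\om>0$,
\[
1+\hat k_\vartheta(\om)=\frac{(1+e^{-\om+i\vartheta})(1+e^{-a\om-i\vartheta})}{1+e^{-(a+1)\om}},\qquad
\frac{1-\hat K(\om)}{1+\hat K(\om)}=\frac{\tanh(\om/2)}{\tanh(a\om/2)}.
\]
We use that $\re\int_0^\infty\log(1+e^{-\om+i\vartheta})\,d\om=\frac{\pi^2}{12}-\frac{\vartheta^2}4$ for $|\vartheta|\le\pi$. The values of $\kappa(0)$ for $k_{\pi/2}$ and for $k_\gamma$ then differ by $-\frac{\pi^2/4-\gamma^2}{4(\pi-\gamma)}$. Those for $-K$ and for $K$ differ by $-\frac{\pi(\pi-2\gamma)}{4(\pi-\gamma)}$. As $T=\frac2\pi\log L+O(1)$, these give the powers $L^{-\alpha_1}$ and $L^{-(\pi-2\gamma)/(2(\pi-\gamma))}$. Finally, Lemma~\ref{lem:b} gives $b_N^2\asymp L^{2\gamma/(\pi-\gamma)}$ for $\gamma>0$, and $b_N^2\asymp\log L$ for $\gamma=0$.
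\end{proof}

\section{Application to FK-percolation: Proofs of Theorems~\ref{thm:one}, \ref{thm:mix} and~\ref{thm:four}}\label{sec:FK}

Throughout this section $L=40R$ and boxes are centred at $o$. The box $\La_{4R}$ then embeds in the cylinder, between heights $\pm L$. All estimates are uniform in even $M\ge4L$. Let $\phi^\circ$ be the FK-measure between heights $\pm M$ with free ends, and $\phi^\bullet$ the one in which each end is wired separately.

\subsection{Percolation tools}

We use the FKG inequality, the spatial Markov property, finite energy and the comparison between boundary conditions without comment \cite{Gri06}. We also use the following results, with the terminology of flower domains from \cite{DM22,GMM26}. A flower domain is bounded by alternating primal and dual arcs, its \emph{petals}. It is \emph{well-separated} if their endpoints are at mutual distances at least $\eta R$, for a small fixed $\eta$.

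\begin{enumerate}[label=(P\arabic*)]
\item (RSW and mixing \cite{DST17}) A rectangle of bounded aspect ratio has a primal, respectively dual, crossing with probability $\gtrsim1$, whatever the boundary conditions at macroscopic distance. For events $A$ depending on $\La_R$, $\phi^\xi_{\La_{2R}}[A]\asymp\phi[A]$ for all $\xi$.
\item (Arm separation \cite[Theorem~8]{GMM26}) With $\phi$-probability $\gtrsim\pi_4(R)$, four alternating arms join $\La_{r_0}$ to distinct petals of a well-separated outer flower domain on $\La_R$.
\item (\cite[Lemma~3.4]{DM22}) With probability $\gtrsim1$, uniformly in the boundary conditions, there is a well-separated double four-petal flower domain between $\La_R$ and $\La_{2R}$. That is, there are an inner and an outer flower domain with four petals each, and corresponding petals are connected.
\item (\cite[Theorem~1.6 and Section~4.2]{DM22}) Let $q>1$. Then $\pi_4(R)\lesssim R^{-\varepsilon}\Delta(R)$ for some $\varepsilon>0$. In a well-separated inner flower domain on $\La_R$, wiring together two primal petals that were not wired raises the probability of crossing $\La_{r_0}$ by an amount $\gtrsim\Delta(R)$.
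\end{enumerate}

The quantities $\pi_1$, $\pi_4$ and $\Delta$ change by a bounded factor when $R$ is doubled \cite{DM22}. By (P1), well-separated petals can be prolonged by paths of their own colour along disjoint tubes of width and length of order $R$, with probability $\gtrsim1$; see the proof of \cite[Lemma~10]{GMM26}.

\subsection{One arm}

Write $\bbP=\bbP_{\beta_*,M}$. Call a cluster \emph{winding} if it contains a circuit around the cylinder. With free ends, the winding loops are the upper and lower boundaries of the winding clusters. Hence $\bbP$ is obtained from $\phi^\circ$ by giving winding clusters the weight
\[
q'=4\cos^2\pi\beta_*=2+2\sin\gamma
\]
instead of $q$. Moreover $\mathcal N=0$ exactly when the cluster of $o$ is winding. Note that $q'\le q$ if and only if $q\ge3$.

\begin{lem}\label{lem:mono}
For $q\ge3$, the measure $\bbP$ and its conditionings on sets of edges satisfy the FKG inequality. Given the configuration outside a contractible region, the law inside lies stochastically between the free and wired FK-measures. For events $A$ depending on $\La_R$, $\bbP[A]\asymp\phi[A]$.
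\end{lem}

\begin{proof}
Opening an edge multiplies the weight by $\sqrt q$ times one of four factors:
\begin{itemize}
\item $1/q$ if it merges two clusters that are not both winding;
\item $1/q'$ if it merges two winding clusters;
\item $q'/q$ if it turns a single non-winding cluster into a winding one;
\item $1$ otherwise.
\end{itemize}
As other edges are opened, the second and third cases can only change to the fourth, and the fourth persists. Since $1\le q'\le q$, the factor is increasing in $\om$, which is the FKG lattice condition. In a contractible region it lies between the corresponding factors for the free and wired measures. This gives the first two assertions.

It also shows that, given the outside of $\La_{2R}$, the law of $\om$ has an increasing density with respect to $\phi^0_{\La_{2R}}$ and a decreasing one with respect to $\phi^1_{\La_{2R}}$. The same is then true of the marginals on $\La_R$. The ratio between the extreme values of the first density is therefore at most the corresponding ratio for the density of $\phi^1_{\La_{2R}}$ with respect to $\phi^0_{\La_{2R}}$ on $\La_R$. This is bounded by (P1).
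\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:one}]
By Proposition~\ref{prop:cyl}, it suffices to show that $\bbP[\mathcal N=0]\asymp\pi_1(R)$. The event $\{\mathcal N=0\}$ implies $o\lra\partial\La_R$. Conversely, it occurs if $o\lra\partial\La_R$ and there is an open circuit around $\La_{R/2}$ in $\La_R$ that is connected to a winding circuit. The latter requires a bounded number of rectangle crossings. For $q\ge3$, Lemma~\ref{lem:mono} and (P1) conclude the proof.

For $q<3$ we use a colouring argument in the spirit of \cite{CM98}. Mark each winding cluster independently with probability $1-q/q'$. Given the marked clusters, the rest of the configuration is an ordinary free FK-configuration on the remaining graph, and so is dominated by $\phi^\circ$. Hence
\[
\bbP[\mathcal N=0]=\tfrac{q'}q\,\bbP[\text{the cluster of $o$ is winding and unmarked}]\lesssim\phi^\circ[o\lra\partial\La_R]\lesssim\pi_1(R).
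\]

For the lower bound, let $W$ be the number of winding clusters meeting the band between heights $\pm L$. Two dual circuits on either side of the band, joined by a dual path, force $W=0$. So $\phi^\circ[W\ge1]\le1-c$ by (P1). Condition on the marked clusters and reveal the other clusters of the band one by one. At every step, the unexplored law is a free FK-measure on a subgraph, so a further winding cluster is found with probability at most $1-c$. The unmarked clusters counted by $W$ thus number at most $1/c$ on average, and $\bbE[W]\le q'/(cq)$.

By Jensen's inequality, no marked cluster meets the band with probability $\bbE[(q/q')^W]\gtrsim1$. On this event, the conditional law dominates the free FK-measure of the band. Under that measure, the cluster of $o$ is winding with probability $\gtrsim\pi_1(R)$, as in the first paragraph.
\end{proof}

\subsection{The mixing rate}

Assume $q>1$. Let $o'$ be the black face at height $0$ between columns $2$ and $3$. Write $A^\xi$ for the event that $o\lra o'$ in $\om^\xi$. We drop the superscript under $\phi^\bullet$ and $\phi^\circ$.

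\begin{lem}\label{lem:local}
For boundary conditions $\xi\le\xi'$ on a graph $G$ containing $\La_R$,
\[
0\le\phi_G^{\xi'}[A^{\xi'}]-\phi_G^\xi[A^\xi]\lesssim\Delta(R).
\]
For the domains and pairs of boundary conditions in \textup{(P4)}, the difference is $\gtrsim\Delta(R)$.
\end{lem}

\begin{proof}
Let $B$ be the set of edges with an endpoint in $\La_{r_0}$, and let $e$ be the first edge of a two-step path from $o$ to $o'$. Couple the two measures monotonically outside $B$, and let $\zeta\le\zeta'$ be the boundary conditions induced on $B$. Let $\delta$ be the probability that $\zeta\ne\zeta'$. For any event determined by $\om|_B$ and by the induced boundary condition, the two probabilities differ by at most $\delta$.

If $\zeta\ne\zeta'$, the density of $\phi_B^{\zeta'}$ with respect to $\phi_B^\zeta$ is increasing and depends on $\om_e$. To see the latter, open only a simple path through $e$ between two vertices wired in $\zeta'$ but not in $\zeta$. Two increasing functions that both depend on $\om_e$ have strictly positive covariance, as one sees by conditioning on $\om_e$. There are finitely many pairs $(\zeta,\zeta')$. Hence the differences of probabilities for $\{\om_e=1\}$ and for $A$ are both of order $\delta$.

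The difference for $\{\om_e=1\}$ is at most $\Delta(R)$, which gives the upper bound. In the setting of (P4), $\delta\gtrsim\Delta(R)$, which gives the lower bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mix}]
By Proposition~\ref{prop:cyl}, we must show that $D_L\asymp\Delta(R)$. Let $\calC$ be the event that there is no winding loop. Under $\phi^\bullet$ it says that the ends are connected, and under $\phi^\circ$ that they are dually connected. The two probabilities are equal by duality.

Let $g$ be the $\phi^\bullet$-probability that height $2L$ is connected to the top, given that all edges below height $L$ are closed. By (P1), a dual winding circuit between heights $L$ and $2L$ has conditional probability $\gtrsim1$. So conditioning on any other configuration below height $L$ changes $g$ only by a bounded factor. With (P1) and the FKG inequality, this yields $\phi^\bullet[\calC]\asymp g^2$.

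\smallskip\noindent\textbf{Reduction to covariances.}
Inserting $\sfE$ identifies $o$ with $o'$. This adds a loop if $A$ occurs and removes one otherwise. Let $\tilde\calC$ be the event that there is no winding loop after the identification. By Lemma~\ref{lem:PF},
\[
\sqrt q\,X^\star=\lim_{M\to\infty}\phi^\star\big[(1+(q-1)\mathbf 1_A)\mathbf 1_{\tilde\calC}\big]/\phi^\star[\calC].
\]
If exactly one of $\calC$ and $\tilde\calC$ occurs, then $o$ and $o'$ belong to distinct clusters of $\La_R$ that both reach its boundary. In addition, the half-cylinders beyond heights $\pm2L$ are both crossed, by primal paths if $\star=\bullet$ and by dual paths if $\star=\circ$. By (P1), this has probability $\lesssim\pi_4(R)g^2$. Therefore, up to an error $O(\pi_4(R))$, the number $\sqrt q\,D_L/(q-1)$ is given for large $M$ by
\begin{equation}\label{eq:three}
\frac{\Cov^\bullet(A,\calC)}{\phi^\bullet[\calC]}+\big(\phi^\bullet[A]-\phi^\circ[A]\big)+\frac{\Cov^\circ(A^c,\calC)}{\phi^\circ[\calC]}.
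\end{equation}
The error is negligible by (P4), and all three terms are non-negative.

Suppose that the configuration outside a domain $G\supset\La_R$ has been revealed under $\phi^\bullet$, and that $\calC$ is still undecided. Then $\calC$ is the event that two classes of the induced boundary condition $\xi$ are connected. Wiring these together gives a boundary condition $\xi'$, and the density of $\phi_G^{\xi'}$ with respect to $\phi_G^\xi$ is proportional to $1+(q-1)\mathbf 1_\calC$. Hence
\begin{equation}\label{eq:cov}
\Cov_G^\xi(A^\xi,\calC)\asymp\phi_G^{\xi'}[A^\xi]-\phi_G^\xi[A^\xi]=\phi_G^{\xi'}[A^{\xi'}]-\phi_G^\xi[A^\xi]-\phi_G^{\xi'}[A^{\xi'}\setminus A^\xi].
\end{equation}
The last event forces four arms, so its probability is $O(\pi_4(R))$.

\smallskip\noindent\textbf{Upper bound.}
The middle term of \eqref{eq:three} is $\lesssim\Delta(R)$ by Lemma~\ref{lem:local}. For the first, condition on the outside of $\La_R$. The event $\calC$ remains undecided with probability $\lesssim g^2$, and the conditional covariance is then $\lesssim\Delta(R)$ by \eqref{eq:cov} and Lemma~\ref{lem:local}. By the same lemma, the conditional probability of $A$ varies by $O(\Delta(R))$. Its covariance with the conditional probability of $\calC$ is therefore $\lesssim\Delta(R)\phi^\bullet[\calC]$. So the first term is $\lesssim\Delta(R)$.

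The third term is treated identically in the dual model. Indeed, $A^c$ says that the upper and lower halves of the face between $o$ and $o'$ are dually connected, and the proof of the upper bound in Lemma~\ref{lem:local} applies to this event.

\smallskip\noindent\textbf{Lower bound.}
Under $\phi^\bullet$, explore a double flower domain as in (P3), then reveal everything outside its inner domain $G$. Consider the event that one outer primal petal is connected to the top, the other is connected to the bottom, and the two dual petals are joined by a dual path around the cylinder. These three connections can be made in disjoint regions, so the event has probability $\gtrsim g^2$.

On this event, the primal petals of $G$ are not wired together, and $\calC$ occurs exactly when they are connected in $G$. By \eqref{eq:cov}, Lemma~\ref{lem:local} and (P4), the conditional covariance of $A$ and $\calC$ is $\gtrsim\Delta(R)$. Off this event it is non-negative.

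At each step of the exploration, the conditional probabilities of $A$ and $\calC$ are both increasing in the edge revealed. The two martingales therefore have non-negative covariance. We conclude that $\Cov^\bullet(A,\calC)\gtrsim g^2\Delta(R)$, so the first term of \eqref{eq:three} is $\gtrsim\Delta(R)$.
\end{proof}

\subsection{Four arms}

\begin{proof}[Proof of Theorem~\ref{thm:four}]
Here $\gamma=0$ and $\beta_*=1/4$, so contractible loops have weight $2$ and winding loops have weight $\sqrt2$. Consider the two strands at a vertex of the grid. Under $\bbP_{1/4}$, let $p_0$ be the probability that they belong to the same loop, $p_2$ the probability that they belong to two distinct winding loops, and $p_1=1-p_0-p_2$. Let $n$ be the mean number of winding loops per row. We will prove that
\begin{equation}\label{eq:goal}
p_2=2\Sigma n/L,\qquad n\asymp1/L,\qquad p_2\asymp\pi_4(R).
\end{equation}
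Since $\Sigma\asymp\log L$ by Lemma~\ref{lem:b}, this implies the theorem.

\smallskip\noindent\textbf{The identity.}
Let $\lambda(\gamma,\beta)$ be the top eigenvalue of $\sfT_\beta$. We expand it in $\gamma$ in two ways. The matrix $V_\beta$ depends on $\gamma$ only through $\log\mathbf c=\log2-\gamma^2/8+O(\gamma^4)$. Pairing with the left eigenvector $\Phi_{-1/4}$ at $\gamma=0$ gives
\[
\log\lambda(\gamma,\tfrac14)=\log\lambda(0,\tfrac14)-\tfrac18\gamma^2L\rho_{\mathbf c}+o(\gamma^2),
\]
where $\rho_{\mathbf c}$ is the density of $\mathbf c$-vertices at $\gamma=0$, computed with the complex weights.

Give an oriented loop the sign $+1$ if it has black on its left, and $-1$ otherwise. A vertex is of type $\mathbf c$ exactly when its two strands have the same sign. The mean sign of a contractible loop is $0$. That of a winding loop is $\pm i\tan(\pi/4)=\pm i$, with opposite signs for consecutive loops. Thus $\rho_{\mathbf c}=p_0+\frac12p_1+p_2$.

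Switching the vertex is a bijection between configurations in which the strands lie on two loops and those in which they lie on one. It preserves the weight if both loops are winding, and halves it otherwise. So $p_0=\frac12p_1+p_2$, and therefore $\rho_{\mathbf c}=\frac23+\frac23p_2$.

For the second expansion, use $\sh(x)=xe^{\gamma^2x^2/6}(1+O(\gamma^4))$ and $L=2N$. Up to $O(\gamma^4)$, this multiplies $\fa(x)$ by the constant $e^{-i\gamma^2\Sigma/3}$. It multiplies the two terms of $\tau(x)/|\sh(i/2)|^L$ by $e^{\gamma^2(Lx^2-N\pm i\Sigma)/6}$. In both cases the phase amounts to increasing $\beta$ by $\gamma^2\Sigma/(6\pi)$. Since the Bethe equations are non-degenerate,
\[
\log\lambda(\gamma,\beta)=-\tfrac1{12}\gamma^2L+\log\lambda\big(0,\beta+\tfrac{\gamma^2\Sigma}{6\pi}\big)+O(\gamma^4).
\]
Differentiating the weight $2\cos\pi\beta$ gives $\partial_\beta\log\lambda(0,\frac14)=-\pi n$. Comparing the two expansions yields $\rho_{\mathbf c}=\frac23+\frac43\Sigma n/L$, which is the first part of \eqref{eq:goal}.

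\smallskip\noindent\textbf{The density of winding loops.}
Let $W$ now be the total number of winding loops under $\bbP=\bbP_{1/4,M}$. By Lemma~\ref{lem:mono} and (P1), each band of height $L$ contains both a primal and a dual winding circuit with probability $\gtrsim1$. So $\bbE[W]\gtrsim M/L$. On the other hand, (P1) gives
\[
\bbE[2^{W/2}]=1/\phi^\circ[2^{-W/2}]\le1/\phi^\circ[W=0]\le e^{CM/L}.
\]
By Jensen's inequality, $\bbE[W]\lesssim M/L$. Hence $n\asymp1/L$.

\smallskip\noindent\textbf{Comparison with $\pi_4$.}
Choose the vertex to correspond to an edge $e$ at $o$. Two distinct winding loops through it produce four arms, so $p_2\lesssim\pi_4(R)$ by Lemma~\ref{lem:mono}.

Conversely, by (P2) and Lemma~\ref{lem:mono}, four separated arms occur with $\bbP$-probability $\gtrsim\pi_4(R)$. With conditional probability $\gtrsim1$, the two primal petals are joined to winding open circuits above and below $\La_R$, and the two dual petals are joined around the cylinder between these circuits. By finite energy, we may also require that $e$ is closed and that the arms start from the endpoints of $e$ and of its dual edge. Each strand at $e$ then separates a winding dual cluster from a winding primal cluster, and the two primal clusters are distinct. So the strands lie on distinct winding loops, and $p_2\gtrsim\pi_4(R)$.
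\end{proof}

\subsection{Thermodynamic quantities}

\begin{proof}[Proof of Corollary~\ref{cor:thermo}]
Let $\mathsf r(n)=\min\{R:R^2\pi_1(R)\ge n\}$, and write $\xi=\xi(p)$. For $1<q\le4$, the scaling relations of \cite[Theorem~1.3 and Section~1.4]{DM22} state that
\begin{gather*}
\phi[0\lra x]\asymp\pi_1(|x|)^2,\qquad\phi[|\mathsf C|\ge n]\asymp\pi_1(\mathsf r(n)),\qquad\mathsf m(h)\asymp\pi_1(\mathsf r(1/h)),\\
\theta(p)\asymp\pi_1(\xi),\qquad\chi(p)\asymp\xi^2\pi_1(\xi)^2,\qquad\xi^2\Delta(\xi)\asymp1/t.
\end{gather*}
For $q<4$, the corollary follows by inserting Theorems~\ref{thm:one} and~\ref{thm:mix}. For $q=4$, these theorems give $\mathsf r(n)\asymp n^{8/15}(\log n)^{1/30}$ and $\xi\asymp t^{-2/3}|\log t|^{1/2}$, and substituting concludes the proof.
\end{proof}

\subsection*{Statement on the use of AI}
The arguments and the text of this paper were produced by an AI system.

\end{document}
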